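# Cohomological invariants of all degrees for $G$-trace forms and self-dual normal bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group and $k$ a field of characteristic $\neq 2$. To two $G$-Galois algebras over $k$ we attach a sequence of classes in the Galois cohomology of finite cyclotomic extensions of $k$. These classes vanish if and only if the two $G$-trace forms are isomorphic. This gives a criterion for the existence of a self-dual normal basis with no hypothesis on $k$ or $G$. We bound the degrees that are needed in terms of the cohomological dimension of $k$, the order of $G$, and the order of a 2-Sylow subgroup. The first two bounds are optimal. So is the third when $G$ is solvable or $-1$ is a sum of two squares in $k$.

## Introduction

Fix a field $k$ of characteristic $\ne 2$ and a finite group $G$. A $G$-Galois algebra $L$ over $k$ carries the $G$-invariant form $q_L(x,y)={\rm Tr}_{L/k}(xy)$. It has a *self-dual normal basis* when some $G$-orbit is an orthonormal basis, that is, when $q_L$ is $G$-isomorphic to the trace form of the split algebra. More generally, one would like to decide when two $G$-Galois algebras satisfy $q_L\simeq_G q_{L'}$.

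A self-dual normal basis always exists if $|G|$ is odd [BL 90]. Bayer-Fluckiger and Serre [BSe 94] treated fields of cohomological dimension $\le 1$ and, among others, groups with elementary abelian 2-Sylow subgroups. Doubled trace forms in virtual cohomological dimension $\le 2$ are studied in [BMPS 04], and the Hasse principle over global fields is proved in [BPS 13]. Bayer-Fluckiger and Parimala showed that invariants of degrees 1 and 2 decide the existence of a self-dual normal basis when ${\rm cd}_2(k)\le 2$ ([BP 17], Theorem 5.3).

For hermitian forms over central simple algebras, Hu and Lourdeaux [HL 26] have recently constructed invariants of all degrees that detect hyperbolicity. Their values lie in unramified cohomology groups, which can be larger than any quotient of the cohomology of the ground field. For trace forms we shall only need finite extensions of $k$.

Let $S$ be a 2-Sylow subgroup of $G$, of order $2^r$. Our invariants are indexed by certain simple factors $A$ of $k[S]$. Each $A$ determines a finite extension $E_A$ of $k$ inside $k(\mu_{2^\infty})$, and we define classes
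$$e^n_A(L,L')\in H^n(E_A,\mathbf Z/2\mathbf Z),\qquad n\ge1,$$
each one when the previous ones vanish (§2). **Over any field $k$ of characteristic $\neq2$, we have $q_L\simeq_G q_{L'}$ if and only if all these classes vanish** (Theorem 3.1). Moreover, it suffices to test the degrees $n\le d$, for any one of the following values of $d$:

1. $d={\rm cd}_2(k)$ (Corollary 3.2);
2. $d=m+1$, if $|G|\le 4^m$ (Theorem 4.1);
3. $d=r$, if $-1$ is a sum of two squares in $k$, or $G$ is solvable, or $S$ is abelian (Theorem 6.1);
4. $d=\lfloor 3r/2\rfloor+1$ (Theorem 6.1).

The first three bounds cannot be lowered (Examples 3.4 and 4.2). We do not know whether $d=r$ suffices in all cases. The theorem of [BP 17] corresponds to the first bound with $d=2$ and $L'$ split. Our form of this case also answers a question raised there (Corollary 3.3).

Theorem 3.1 combines the Milnor conjecture with the restriction to $S$ developed in [BSe 94], [BP 11] and [BPS 13]. The second bound uses Karpenko's hyperbolicity theorems. The last two take most of the work. The forms that define the invariants have dimension divisible by $[G:S]$, and in §§5–6 we replace them by forms small enough for the Arason–Pfister theorem to apply.

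## §1. Notation and preliminaries

### 1.1. Quadratic forms

All fields have characteristic $\neq 2$. For a field $K$, let $\Gamma_K$ be its absolute Galois group and $H^n(K)=H^n(\Gamma_K,\mathbf Z/2\mathbf Z)$. Let $W(K)$ be the Witt ring and $I^n(K)$ the $n$-th power of its fundamental ideal. We write $\dim_{\rm an}$ for the dimension of the anisotropic part. We use the following results.

* There are canonical isomorphisms $e_n:I^n(K)/I^{n+1}(K)\to H^n(K)$ ([Vo 03], [OVV 07]).
* (*Hauptsatz*, [AP 71].) If $q\in I^n(K)$ and $\dim_{\rm an}q<2^n$, then $q=0$.
* For $E/K$ finite and separable, the transfer ${\rm Tr}_{E/K}$ maps $I^n(E)$ into $I^n(K)$ ([Ar 75]).

Note also that forms of odd dimension are invertible modulo $I^n(K)$.

### 1.2. Twists

A *$G$-form* is a non-degenerate quadratic space on which $G$ acts by isometries. The symbols Ind and Res denote induction from $S$ to $G$ and restriction from $G$ to $S$.

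Throughout, $L$ and $L'$ are $G$-Galois algebras over $k$, given by homomorphisms $\phi,\phi':\Gamma_k\to G$. Let $X$ be a $G$-form over an extension $K$ of $k$. Twisting by the cocycle $\Gamma_K\to\Gamma_k\to G\to O(X)$ defined by $\phi$ gives a quadratic form $X_\phi$ over $K$. Twisting commutes with sums, tensor products, scalar extensions and transfers, and it preserves hyperbolicity. Put
$$\Delta(X)=X_\phi-X_{\phi'}\in W(K).$$
The $G$-form $q_L$ is the twist of the unit form on $k[G]$, where $\phi$ acts through right translations and $G$ through left translations ([BSe 94], §1).

### 1.3. The group algebra of $S$

For $m\geq2$, let $\zeta_m$ be a primitive $2^m$-th root of unity in $\mathbf C$, and let $R_m=\mathbf Q(\zeta_m+\zeta_m^{-1})$. Let $\sigma$ be the involution $g\mapsto g^{-1}$ of a group algebra.

By Roquette's theorem ([Ro 58]; [Bo 10], Chapter 9), each simple $\mathbf Q[S]$-module $V$ is induced, with the same endomorphism algebra, from the faithful simple module of a cyclic, dihedral, semidihedral or generalized quaternion subquotient of $S$. Inspection of these groups gives two facts.

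(a) ${\rm End}(V)$ is a field $R_m$, a totally imaginary quadratic extension of $R_m$, or the quaternion algebra $(-1,-1)$ over $R_m$. Being positive, $\sigma$ is respectively orthogonal, unitary or symplectic on the corresponding factor of $\mathbf Q[S]$.

(b) As an $R_m[S]$-module, $V$ is induced either from a character with values $\pm1$ (and then $m=2$), or from the plane $\mathbf Q(\zeta_m)$. On this plane the subgroup acts through multiplications by roots of unity, possibly composed with complex conjugation.

To see (b) for a semidihedral, resp. quaternion, group, induce from a dihedral, resp. cyclic, subgroup of index 2.

Now let $K$ be any field. Extending scalars from the prime field, we see that a $\sigma$-stable simple factor of $K[S]$ is split if it is orthogonal or unitary, and has index $\le2$ if it is symplectic. Let $\mathcal A(K)$ be the set of $\sigma$-stable simple factors that are not split symplectic. These are the factors whose simple module carries an $S$-form.

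For $A\in\mathcal A(K)$, let $E_A$ be the fixed field of $\sigma$ in the center of $A$. Let $V_A$ be the simple $A$-module, and set $n_A=\dim_{E_A}V_A$. The algebra $D_A={\rm End}_A(V_A)$ is $E_A$, a quadratic extension of $E_A$, or a quaternion algebra over $E_A$. The module $V_A$ is an $S$-form over $E_A$, and the adjoint involution on $D_A$ is the canonical one ([KMRT 98], §4). Hence the form on $V_A$ is unique up to a factor in $E_A^\times$. The integer $n_A$ is a power of 2. It equals 1 exactly for the factors given by homomorphisms $S\to\{\pm1\}$.

If $K\subset K'$, every $A'\in\mathcal A(K')$ is a factor of $A\otimes_KK'$ for a unique $A\in\mathcal A(K)$. We may then take $V_{A'}=V_A\otimes_{E_A}E_{A'}$.

### 1.4. Components of an $S$-form

Let $W_S(K)$ be the Witt ring of $S$-forms over $K$. For an $S$-form $U$ and $A\in\mathcal A(K)$, let $U_A=(U\otimes_KV_A)^S$, with the restriction of the product form. This defines a homomorphism $W_S(K)\to W(E_A)$, compatible with scalar extension.

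**Lemma 1.1.** *Every $U\in W_S(K)$ is represented by an orthogonal sum of forms ${\rm Tr}_{E_A/K}(\langle c\rangle V_A)$, with $A\in\mathcal A(K)$ and $c\in E_A^\times$, whose $A$-isotypic part has dimension*
$$\frac{\dim_KA}{n_A}\,\dim_{\rm an}U_A .$$
*In particular, $U=0$ if and only if all the $U_A$ are zero.*

**Proof.** Since $K[S]$ is semisimple, $U$ has a representative with no non-zero totally isotropic submodule. Its simple submodules are non-degenerate, so it is an orthogonal sum of forms of the stated kind. Let $c_1,\dots,c_j$ be the scalars occurring for $A$.

The space $(V_A\otimes_{E_A}V_A)^S$ is $D_A$ with the form $\langle n_A\rangle N$, where $N$ is the norm form of $D_A$. Hence $U_A\simeq\langle n_A\rangle\langle c_1,\dots,c_j\rangle\otimes N$. If $\sum c_iN(d_i)=0$, then $\{(d_1v,\dots,d_jv):v\in V_A\}$ is a totally isotropic submodule, so all $d_i$ are zero. Thus $U_A$ is anisotropic, of dimension $j[D_A:E_A]$. The formula follows, because $\dim_{E_A}A=n_A^2/[D_A:E_A]$. ∎

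## §2. The invariants

For $A\in\mathcal A(k)$, set
$$q_A(L)=({\rm Ind}\,V_A)_\phi,\qquad \Delta_A=q_A(L)-q_A(L')\in I(E_A).$$
Under right translations, $(k[G]\otimes_kV_A)^S$ is the $G$-form $\langle 2^r\rangle\,{\rm Ind}\,V_A$. Twisting gives
$$({\rm Res}\,q_L)_A\simeq\langle 2^r\rangle\, q_A(L).\tag{1}$$

**Definition.** If $\Delta_A\in I^n(E_A)$, put $e_A^n(L,L')=e_n(\Delta_A)\in H^n(E_A)$.

This class does not change when the form on $V_A$ is scaled. It vanishes exactly when the next one is defined. We say that $L$ and $L'$ *agree in degrees $\le d$* if $e^n_A(L,L')=0$ for all $A$ and all $n\le d$. Equivalently, $\Delta_A\in I^{d+1}(E_A)$ for all $A$.

**Proposition 2.1.** *Suppose that $L$ and $L'$ agree in degrees $\le d$. Then $\Delta(X)\in I^{d+1}(K)$ for every extension $K/k$ and every $G$-form $X$ over $K$. In particular, $L\otimes K$ and $L'\otimes K$ agree in degrees $\le d$.*

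**Proof.** Let $U$ be an $S$-form over $K$. By Lemma 1.1 and 1.3, $\Delta({\rm Ind}\,U)$ is a sum of terms ${\rm Tr}_{E_B/K}(\langle c\rangle\,\Delta_A\otimes E_B)$, where $B\in\mathcal A(K)$ lies over $A\in\mathcal A(k)$. It therefore belongs to $I^{d+1}(K)$.

Let $Y={\rm Ind}\langle1\rangle$. Since ${\rm Ind}\,{\rm Res}\,X\simeq X\otimes Y$, we have
$$\Delta({\rm Ind}\,{\rm Res}\,X)=Y_\phi\,\Delta(X)+X_{\phi'}\,\Delta(Y).$$
Hence $Y_\phi\,\Delta(X)\in I^{d+1}(K)$. The form $Y_\phi$ has odd dimension $[G:S]$, and the result follows. ∎

In degrees 1 and 2 the invariants come from $H^n(G)=H^n(G,\mathbf Z/2\mathbf Z)$. For $x\in H^n(G)$, write $x_L=\phi^*(x)\in H^n(k)$. Let $w_A\in H^2(G)$ be the second Stiefel–Whitney class of ${\rm Ind}\,V_A$, that is, the pull-back to $G$ of the Pin covering of its orthogonal group over a separable closure.

**Proposition 2.2.** *The algebras $L$ and $L'$ agree in degrees $\le 1$ if and only if $x_L=x_{L'}$ for all $x\in H^1(G)$. In that case, $e^2_A(L,L')$ is the image of $(w_A)_L+(w_A)_{L'}$ in $H^2(E_A)$.*

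**Proof.** For any $G$-form $X$ we have $e_1(\Delta(X))=x_L+x_{L'}$, where $x\in H^1(G)$ is the determinant of the representation. This proves one implication. The other follows from Proposition 2.1, applied to the $G$-forms of dimension one over $k$.

Let $q={\rm Ind}\,V_A$, and let $\tau:\Gamma_{E_A}\to O(q)$ be given by $\phi$. Fröhlich's formula [Fr 85] reads
$$w_2(q_\phi)=w_2(q)+w_1(q)w_1(\tau)+w_2(\tau)+{\rm sp}_2(\tau).$$
Here $w_2(\tau)$ is the image of $(w_A)_L$. The classes $w_1(\tau)$ and ${\rm sp}_2(\tau)$ depend only on the composites of $\tau$ with the determinant and the spinor norm. These two maps take values in groups of exponent 2, so under our hypothesis the composites are the same for $\phi$ and $\phi'$. Finally, $e_2(q_\phi-q_{\phi'})=w_2(q_\phi)+w_2(q_{\phi'})$, since the two forms have the same dimension and determinant. ∎

## §3. Trace forms and self-dual normal bases

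**Theorem 3.1.** *The following are equivalent:*

(i) *$q_L\simeq_Gq_{L'}$;*

(ii) *$\Delta_A=0$ for all $A\in\mathcal A(k)$;*

(iii) *$e^n_A(L,L')=0$ for all $A\in\mathcal A(k)$ and all $n\geq1$.*

*For $L'$ split, these conditions are equivalent to the existence of a self-dual normal basis of $L$.*

**Proof.** Conditions (ii) and (iii) are equivalent by 1.1, and (i) implies (ii) by (1).

Assume (ii). By (1) and Lemma 1.1, the forms ${\rm Res}\,q_L$ and ${\rm Res}\,q_{L'}$ have the same Witt class. Their underlying modules are isomorphic, so the forms are isomorphic ([BPS 13], Proposition 2.6.1).

Over a suitable extension $k'/k$ of odd degree, $q_L$ and $q_{L'}$ are induced from $S$ ([BPS 13], Lemma 1.2.1). By [BPS 13], Theorem 1.1.2, two $G$-forms induced from $S$ are isomorphic as soon as their restrictions to $S$ are. So $q_L\simeq_G q_{L'}$ over $k'$. Isomorphism of $G$-forms descends along extensions of odd degree ([BL 90], Theorem 4.1), which gives (i). ∎

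**Corollary 3.2.** *If ${\rm cd}_2(k)\le d$, then $q_L\simeq_Gq_{L'}$ if and only if $L$ and $L'$ agree in degrees $\le d$.*

**Proof.** The fields $E_A$ are finite over $k$, so $H^n(E_A)=0$ for $n>d$. ∎

With Proposition 2.2 we obtain:

**Corollary 3.3.** *Let ${\rm cd}_2(k)\le2$. Then $q_L\simeq_Gq_{L'}$ if and only if $x_L=x_{L'}$ for all $x\in H^1(G)$ and, for every $A\in\mathcal A(k)$, the classes $(w_A)_L$ and $(w_A)_{L'}$ become equal over $E_A$.*

In particular, over such a field $L$ has a self-dual normal basis if $x_L=0$ for all $x$ in $H^1(G)$ and $H^2(G)$. This answers the question in [BP 17], Remark (i) after Corollary 5.4.

**Example 3.4** (compare [BSe 94]). Let $r\geq1$ and $G=\mathbf F_{2^r}\rtimes\mathbf F_{2^r}^\times$, so that $S\simeq(\mathbf Z/2\mathbf Z)^r$. Let $\phi:\Gamma_k\to S$ be given by $a_1,\dots,a_r\in k^\times$, and let $L'$ be split.

For the trivial factor we have $\Delta_A=0$. For any other factor, ${\rm Res}\,{\rm Ind}\,V_A$ is the sum of the non-trivial characters of $S$, so that
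$$\Delta_A=\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_r\rangle-2^r\in I^r(k).$$
If $I^r(k)\neq0$, there are both anisotropic and hyperbolic $r$-fold Pfister forms, so we can choose the $a_i$ with $\Delta_A\ne0$. Then the invariants of degree $<r$ vanish, but $L$ has no self-dual normal basis.

It follows that the conclusion of Corollary 3.2 holds for all groups and all finite extensions of $k$ *only if* ${\rm cd}_2(k)\le d$.

The next result shows that the degree in which $L$ and $L'$ first disagree is intrinsic.

**Proposition 3.5.** *The algebras $L$ and $L'$ agree in degrees $\le d$ if and only if $q_L\simeq_Gq_{L'}$ over every extension $K$ of $k$ with ${\rm cd}_2(K)\le d$.*

**Proof.** Necessity follows from Proposition 2.1 and Corollary 3.2.

Suppose that $\Delta_A\notin I^{d+1}(E_A)$. Knebusch's degree filtration coincides with the filtration by the $I^n$ ([OVV 07], §4). So, over some extension, $\Delta_A$ is the class of a scalar multiple of an anisotropic $n$-fold Pfister form, with $n\le d$. This form stays anisotropic over extensions of odd degree and over function fields of $(d+1)$-fold Pfister forms.

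Iterating such extensions, as in Merkurjev's tower construction, gives a field $K$ over which $\Delta_A\neq0$, with $\Gamma_K$ a pro-2-group and $I^{d+1}(K)=0$. Then ${\rm cd}_2(K)\le d$, and by (1) the trace forms are not isomorphic over $K$. ∎

## §4. A bound in terms of the order of $G$

**Theorem 4.1.** *Assume that $|G|\le4^m$. Then $q_L\simeq_Gq_{L'}$ if and only if $L$ and $L'$ agree in degrees $\le m+1$.*

**Proof.** Suppose that the trace forms are not isomorphic. By [BP 17], 1.3 and 1.5, and [BSe 94], Proposition 1.5.1, the quotient of $k[G]$ by its radical has a $\sigma$-stable simple factor $B$ on which $L$ and $L'$ define non-isomorphic rank one hermitian forms $h,h'$. Thus $h\perp-h'$ is not hyperbolic. The factor $B$ is not that of the trivial representation, so $(\deg B)^2<|G|$ and $\deg B<2^m$.

Let $E_B$ be the fixed field of $\sigma$ in the center of $B$. We claim that there is an extension $K/E_B$ over which $h\perp-h'$ is still not hyperbolic and $B$ becomes ${\rm End}_D(X)$. Here $D$ is $K$, a quadratic field extension of $K$, or a quaternion division algebra over $K$, according as $B$ is orthogonal, unitary or symplectic.

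In the first two cases this follows from Karpenko's theorems: a non-hyperbolic orthogonal or unitary involution remains non-hyperbolic over some extension of the fixed field that splits the algebra ([Ka 10], [Ka 12]). In the symplectic case take $K=E_B$. Indeed, $B$ comes from an algebra of exponent $\le2$ over a number field or a finite field, so it has index $\le2$. It is not split, since $h\not\simeq h'$. This proves the claim.

Over $K$, the involution is adjoint to a $G$-invariant hermitian form on $X$, relative to the canonical involution of $D$. Under Morita equivalence, $h$ and $h'$ correspond to its twists by $\phi$ and $\phi'$. By Jacobson's theorem, such hermitian forms are determined by their underlying quadratic forms ([Sch 85], Chapter 10, §1). So $X$, viewed as a $G$-form over $K$, satisfies $\Delta(X)\neq0$.

Since $\dim_KX\le2\deg B$, we have $\dim_{\rm an}\Delta(X)<2^{m+2}$. Hence $\Delta(X)\notin I^{m+2}(K)$. By Proposition 2.1, $L$ and $L'$ do not agree in degrees $\le m+1$. The converse is part of Theorem 3.1. ∎

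**Example 4.2.** The bound is optimal for every $m\geq1$. Let $G$ be the central product of a cyclic group of order 4 and $m-1$ dihedral groups of order 8. It has order $4^m$. Its central involution $z$ acts non-trivially on just one factor of $\mathbf R[G]$, namely $A=M_{2^{m-1}}(\mathbf C)$, and $n_A=2^m$.

Take $k=\mathbf R$, let $\phi$ have image $\{1,z\}$, and let $L'$ be split. Then $\Delta_A=\pm2^{m+1}$, and the other factors give 0. The first non-zero invariant has degree $m+1$.

## §5. Stable characters

In this section $K$ is one of the fields $R_m$. A function on $S$ is *stable* if it takes equal values on elements that are conjugate in $G$. Let $N$ be the ring of stable virtual characters of $K[S]$-modules. By 1.3 (a), a stable virtual complex character lies in $N$ if and only if its values are in $K$ and each symplectic irreducible character occurs in it with even multiplicity.

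We need small generators of the additive group $N$. For $f\in N$ put
$$\omega(f)=\sum_{\chi\neq1}\chi(1)\max\bigl(\chi(1),|\langle f,\chi\rangle|\bigr),$$
where $\chi$ runs over the non-trivial irreducible complex characters of $S$. Note that $\omega(0)=|S|-1$.

**Lemma 5.1.** *Assume that $G$ is solvable, or that elements of $S$ conjugate in $G$ are conjugate in $N_G(S)$. Then $N$ is generated by elements $f$ with $\omega(f)=|S|-1$.*

**Proof.** Call a non-zero stable complex character *indecomposable* if it is not a sum of two such characters. In both cases the indecomposable characters are linearly independent. For $G$ solvable this is Sambale's result ([Sa 24], Theorem 2), which rests on Isaacs' theory of partial characters. In the other case they are the sums over the $N_G(S)$-orbits of irreducible characters.

Any virtual character becomes a character after adding a multiple of the regular character, which is stable. Hence the indecomposable characters form a $\mathbf Z$-basis of the group of stable virtual characters. All of them occur in the regular character, since each is a summand of a multiple of it.

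Let $\psi_1,\dots,\psi_s$ be their sums over the $\Gamma_K$-orbits. The regular character is $\sum a_i\psi_i$ with all $a_i\ge1$, and
$$\bigoplus 2\mathbf Z\psi_i\subset N\subset\bigoplus\mathbf Z\psi_i.$$
Call $f=\sum b_i\psi_i\in N$ *small* if $|b_i|\le a_i$ for all $i$. Then $|\langle f,\chi\rangle|\le\chi(1)$ for all $\chi$, so $\omega(f)=|S|-1$.

The group $N$ is generated by the $2\psi_i$ and by its elements with coordinates in $\{0,1\}$. The latter are small, and so is $2\psi_i$ if $a_i\ge2$. If $a_i=1$, let $v\in N$ be obtained from the regular character by reducing its coordinates modulo 2 to $0$ or $1$. Then $2\psi_i$ is the difference of the small elements $v$ and $v-2\psi_i$. ∎

**Lemma 5.2.** *For any $G$, the group $N$ is generated by elements $f$ with $\omega(f)\le|S|^{3/2}+|S|-1$.*

**Proof.** Put $\|f\|^2=\sum_{g\in S}f(g)^2$. By the Cauchy–Schwarz inequality, $\sum\chi(1)|\langle f,\chi\rangle|\le\|f\|$. Hence $\omega(f)\le\|f\|+|S|-1$.

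We shall find an orthogonal basis $(f_i)$ of $N\otimes\mathbf Q$, contained in $N$, with $\sum\|f_i\|^2\le|S|^3$. This suffices. Indeed, $N$ is then generated by the $f_i$ and by elements with coordinates in $[-\frac12,\frac12]$, and all of these have norm $\le|S|^{3/2}$.

For odd $a$, let $\gamma_a$ be the automorphism of $\mathbf Q(\mu_{2^\infty})$ raising the roots of unity to the power $a$. Let $\mathcal V$ be the space of stable functions $f:S\to K$ with $f(g^a)=\gamma_af(g)$ for all $g$ and $a$. It contains $N$. Partition $S$ into classes $Y$, two elements being equivalent if they generate subgroups that are conjugate in $G$.

Fix $Y$ and an element $g\in Y$, of order $2^e$. An element of $\mathcal V$ supported on $Y$ is determined by its value at $g$. This value is an arbitrary element of the subfield of $K$ fixed by all $\gamma_a$ such that $g^a$ is conjugate to $g$ in $G$. That subfield is some $R_l\subset\mathbf Q(\mu_{2^e})$, of degree $\delta=2^{l-2}$. It has the basis
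$$b_0=1,\qquad b_j=\zeta_l^j+\zeta_l^{-j}\quad(0<j<\delta).$$
This basis is orthogonal for the trace form, with ${\rm Tr}(b_0^2)=\delta$ and ${\rm Tr}(b_j^2)=2\delta$ for $j>0$.

Let $f_{Y,j}\in\mathcal V$ be supported on $Y$, with value $|S|b_j/\delta$ at $g$. As we run through $Y$, each element of ${\rm Gal}(R_l/\mathbf Q)$ is applied to this value equally often. So the $f_{Y,j}$ form an orthogonal basis of $\mathcal V$, and
$$\sum_j\|f_{Y,j}\|^2=|Y|\,|S|^2\,\frac{2\delta-1}{\delta^2}\le|Y|\,|S|^2 .$$

It remains to see that $f_{Y,j}\in N$. Group the elements of $Y$ according to the subgroup they generate. This shows that $\delta\langle f_{Y,j},\chi\rangle$ is a sum of traces, from $\mathbf Q(\mu_{2^e})$ to $\mathbf Q$, of algebraic integers.

If $e\ge2$, these traces are divisible by $2^{e-1}$, hence by $2\delta$. So all multiplicities are even integers. If $e\le1$, the multiplicity is the integer $\sum_{h\in Y}\chi(h)$. It is even for symplectic $\chi$, because the eigenspaces of each $h$ are then symplectic. ∎

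## §6. Bounds in terms of a 2-Sylow subgroup

Recall that $|S|=2^r$.

**Theorem 6.1.** *We have $q_L\simeq_Gq_{L'}$ if and only if $L$ and $L'$ agree in degrees $\le d$, where $d=\lfloor3r/2\rfloor+1$. One can take $d=r$ in each of the following cases:*

(a) *$-1$ is a sum of two squares in $k$ (for instance, ${\rm char}\,k>0$);*

(b) *$G$ is solvable;*

(c) *elements of $S$ that are conjugate in $G$ are conjugate in $N_G(S)$ (for instance, $S$ is abelian).*

By Example 3.4, the value $d=r$ is optimal for every $r\ge1$, in each of the three cases.

We first set up the proof. Assume that $d\ge r$ and that $L$ and $L'$ agree in degrees $\le d$. By Proposition 2.1 and [BL 90], we may replace $k$ by an extension of odd degree. After conjugation, we may therefore assume that $\phi$ and $\phi'$ take values in $S$.

Fix $A\in\mathcal A(k)$ and put $E=E_A$. By Theorem 3.1, it is enough to prove that $\Delta_A=0$. Let $A_0$ be the factor over the prime field that lies below $A$, and let $K=E_{A_0}\subset E$. Thus $K$ is a finite field or a field $R_m$.

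For $U\in W_S(K)$, set
$$x(U)=(U\otimes E)_\phi-(U\otimes E)_{\phi'}\in W(E).$$
The map $x$ is $W(K)$-linear. Let $T={\rm Res}\circ{\rm Ind}$. Proposition 2.1 shows that $x(TU)\in I^{d+1}(E)$ for all $U$. Moreover $\Delta_A=x(U_0)$, where $U_0=TV_{A_0}$.

Let $\ell(U)$ be the dimension of the representative of $U\otimes E$ given by Lemma 1.1, with the part on which $S$ acts trivially removed. Each non-trivial $B\in\mathcal A(K)$ contributes at most
$$\frac{\dim_KB}{n_B}\,\dim_{\rm an}U_B\tag{2}$$
to $\ell(U)$. The removed part contributes nothing to $x(U)$, so $\dim_{\rm an}x(U)\le2\ell(U)$. The Hauptsatz gives
$$x(U)\in I^{d+1}(E)\ \text{ and }\ \ell(U)<2^d\quad\Longrightarrow\quad x(U)=0.\tag{3}$$

Let $\rho$ be the unit form on $K[S]$. We have $T\rho=[G:S]\rho$, so $x(\rho)\in I^{d+1}(E)$. Since $\ell(\rho)<|S|$, (3) yields
$$x(\rho)=0.\tag{4}$$
Note that $\rho_B$ has dimension one when $n_B=1$.

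**Proof of Theorem 6.1 in positive characteristic.** The fields $E_B$ are finite, so $\dim_{\rm an}U_B\le2$ for all $U$ and $B$. Hence (2) is at most $\dim B$ when $n_B\geq2$.

Consider the four classes $U=U_0+c\rho$, with $c\in W(K)$. If $n_B=1$, their $B$-components run through $W(K)$. So their anisotropic dimensions are $0,1,1,2$, with average $1=\dim B$. Hence $\ell(U)\le|S|-1$ for some $c$. By (4) and (3), $x(U_0)=x(U)=0$. ∎

From now on the characteristic is 0. We call a form over $R_m$, with or without an action of $S$, *good* if it is totally positive definite and its completion at every odd prime contains an invariant self-dual lattice.

**Lemma 6.2.** *A good quadratic form over $R_m$ is isomorphic to $\langle1,\dots,1\rangle$ or to $\langle1,\dots,1,t\rangle$, where $t=2+\zeta_m+\zeta_m^{-1}$.*

**Proof.** Consider the maximal totally real pro-2-extension of $\mathbf Q$ unramified at the odd primes. By the Kronecker–Weber theorem, its Galois group has abelianization $\mathbf Z_2$. The group is therefore procyclic, and the extension is $\bigcup R_m$.

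The square root of the determinant of a good form lies in this extension, hence in $R_{m+1}=R_m(\sqrt t)$. So the determinant is $1$ or $t$ modulo squares. The Hasse invariant of a good form is trivial at the real places and at the odd primes. By reciprocity it is also trivial at the unique prime above 2. The two displayed forms are good, so the Hasse–Minkowski theorem concludes the proof. ∎

Write $\eta=\langle t\rangle-\langle1\rangle\in W(R_m)$, the field being clear from the context. The lemma gives $\langle t,t\rangle\simeq\langle1,1\rangle$, so $2\eta=0$.

By 1.3 (b), we may choose $V_{A_0}$ and all the $V_B$, for $B\in\mathcal A(K)$, to be good. When $n_B=1$ we take the form $\langle1\rangle$. Let $P\subset W_S(K)$ be the subring generated by the good $S$-forms. It is stable under $T$, and it contains $U_0$, $\rho$ and $\eta$.

If $U$ is good, so is $U_B$, because $|S|$ is a unit at the odd primes. Hence, for all $U\in P$,
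$$U_B=m_B+\epsilon_B\,\eta\ \text{ in }W(E_B),\qquad m_B\in\mathbf Z,\ \ \epsilon_B\in\{0,1\}.\tag{5}$$
The anisotropic dimension of $U_B$ is $|m_B|$ if $m_B\neq0$, and $2\epsilon_B$ otherwise.

For a good form, the signature $m_B$ is $[D_B:E_B]$ times the multiplicity of $V_B$. So taking characters defines a homomorphism ${\rm ch}$ from $P$ to the group of virtual characters of $K[S]$-modules. It is onto: all simple factors of $K[S]$ belong to $\mathcal A(K)$, since $K$ is real, and the forms ${\rm Tr}_{E_B/K}V_B$ are good. Its kernel is killed by 2, by (5) and Lemma 1.1.

**Proposition 6.3.** *If the group $N$ of §5 is generated by elements $f$ with $\omega(f)<2^d$, then $x(U_0)=0$.*

**Proof.** Let $P'$ be the group of those $U\in P$ with ${\rm ch}\,U\in N$ and $x(U)\in I^{d+1}(E)$. It contains $U_0$. We first show that ${\rm ch}:P'\to N$ is onto.

Let $u\in N$ be the permutation character of $S$ on $G/S$. For stable $f$ we have ${\rm Res}\,{\rm Ind}\,f=uf$. The values $c$ of $u$ are odd integers. So the relation $\prod_c(u-c)=0$ provides $h\in\mathbf Z[u]$ such that $uh$ is an odd integer $a$.

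Given $f\in N$, choose $U_1,U_2\in P$ with characters $hf$ and $f$. Then $U_3=TU_1-aU_2$ has character 0, so $2U_3=0$. The class $U=U_2+U_3$ has character $f$ and satisfies $aU=TU_1$. Thus $U\in P'$.

Since $\omega(0)<2^d$, it follows that $P'$ is generated by classes $U$ whose character $f$ satisfies $\omega(f)<2^d$. Fix such a class, and let $U'=U+\eta\rho$. It has the same character, and $x(U')=x(U)$ by (4). We estimate (2) for $U$ and $U'$. The sums below are over the irreducible characters $\chi$ belonging to $B$.

* If $m_B\ne0$, both values equal $\sum\chi(1)|\langle f,\chi\rangle|$.
* If $m_B=0$ and $n_B\ge2$, both are at most $\dim B=\sum\chi(1)^2$.
* If $m_B=0$ and $n_B=1$, then $\{U_B,U'_B\}=\{0,\eta\}$, and the average of the two values is 1.

Therefore $\ell(U)+\ell(U')\le2\omega(f)$. So (3) applies to one of $U,U'$, and $x(U)=0$. ∎

**Proof of Theorem 6.1 in characteristic 0.** For all $r\geq0$ we have
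$$2^{3r/2}+2^r-1<2^{\lfloor3r/2\rfloor+1}.$$
So the general bound follows from Lemma 5.2 and Proposition 6.3. Cases (b) and (c) follow in the same way from Lemma 5.1.

Consider case (a), with $d=r$. By Burnside's fusion lemma, (c) covers abelian $S$, so assume that $S$ is not abelian. We have $4=0$ in the Witt ring of any extension of $k$. Over such an extension, each class (5) has anisotropic dimension $\le2$, and exactly 1 if $m_B$ is odd. Hence, for $U\in P$, a factor $B$ contributes at most $2\dim B/n_B$ to $\ell(U)$.

By (3), it suffices to find $U\in P$ with $x(U)=x(U_0)$ and $\ell(U)<|S|$. Let $\Lambda={\rm Hom}(S,\{\pm1\})$. We view its elements both as factors of $K[S]$ and as $S$-forms of dimension one. By the parity of a component we mean the parity of its dimension.

*Case 1: every non-commutative factor $B$ has $n_B\ge4$.* For one of the classes $U=U_0$ and $U=U_0+\rho$, at least half of the components $U_\lambda$ with $\lambda\in\Lambda\setminus\{1\}$ are odd. Let $s\le|S|/2$ be the order of the abelianization of $S$. The commutative factors contribute at most $\frac32(s-1)$ to $\ell(U)$, and the others at most $\frac12(|S|-s)$. Thus $\ell(U)<\frac12|S|+s\le|S|$.

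*Case 2: some non-commutative factor has $n_B=2$.* Then $S$ has a non-abelian image in $O_2(\mathbf R)$, so it maps onto the dihedral group of order 8. Consequently there are distinct non-trivial $\lambda,\mu\in\Lambda$ whose cup product in $H^2(S)$ is zero.

The twists of $Z=(1-\lambda)(1-\mu)$ by $\phi$ and $\phi'$ are 2-fold Pfister forms with trivial invariant, so they are hyperbolic. We may therefore add to $U_0$ any class $c\,\nu Z$, with $c\in\mathbf Z+\mathbf Z\eta$ and $\nu\in\Lambda$, without changing $x(U_0)$. This adds $\pm c$ to the four components indexed by the coset $\nu\langle\lambda,\mu\rangle$, and leaves the others unchanged.

In each coset, consider the $j$ components indexed by non-trivial characters, so that $j=3$ or $4$. If they have the same parity, choose $c\in\{0,1\}$ to make them all odd. Otherwise one parity class has one or two members, and we choose $c$ to make one of these zero. At most one further component is then even. In both situations the coset contributes at most $j$ to $\ell$.

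The factors with $n_B\geq2$ contribute at most $\dim B$ each. So the resulting class $U$ has $\ell(U)\le|S|-1$. ∎

**Remark.** Let $d(r)$ be the least degree that suffices for all fields and all groups with $|S|=2^r$. We have proved that $r\le d(r)\le\lfloor3r/2\rfloor+1$, and we leave open whether $d(r)=r$. A counterexample would have to fail all of (a), (b) and (c).
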